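\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\into}{\rightsquigarrow}

\newtheorem{thm}{\sc Theorem}
\newtheorem{lem}{\sc Lemma}
\newtheorem*{cor*}{\sc Corollary}
\newtheorem*{prop*}{\sc Proposition}
\newtheorem*{rem*}{\sc Remark}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\title{How much room does a symplectic polydisk need?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By a theorem of Guth, the smallest radius and the volume decide whether one
polydisk in $\R^{2n}$ embeds symplectically into another, up to an unspecified
constant which depends on $n$. How large is this constant? We show that the
volume requires only a dilation which is independent of $n$ and can be taken
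arbitrarily close to $1$, provided that the smallest radius is given a factor of
order $\sqrt{n}$. In particular, dilating the target by $5\sqrt{n}$ always
suffices. In dimension six we place the optimal dilation between $1.41$ and
$1.51$.
\end{abstract}

\centerline{\small Mathematics Subject Classification: 53D05, 53D35.}

\medskip

\centerline{\small Keywords: symplectic embedding, polydisk, symplectic folding.}

\section*{Introduction}

Let $D(a)\subset \R^2$ be the open disk of area $a$ centered at the origin, and let
\[
P(a) = P(a_1,\dots,a_n) := D(a_1)\times \dots \times D(a_n) \subset \R^{2n}
\]
carry the product symplectic form. In the statements of the theorems the areas
are listed in non-decreasing order. If $P(a)$ embeds symplectically into $P(b)$,
then
\begin{equation}
\label{nec}
a_1 \leq b_1, \qquad a_1\cdots a_n \leq b_1 \cdots b_n,
\end{equation}
by Gromov's non-squeezing theorem \cite{gro85} and by the preservation of volume.
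L.~Guth \cite{gut08} discovered that these two conditions are sufficient up to a
constant: there is a number $G(n)$ such that the embedding exists whenever
\begin{equation}
\label{guth}
G(n)\, a_1 \leq b_1, \qquad G(n)\, a_1\cdots a_n \leq b_1 \cdots b_n.
\end{equation}
Equivalently, the number
\[
C(n) := \inf \bigl\{ \lambda>0 \mid \mbox{(\ref{nec}) implies that $P(a)$ embeds
symplectically into $P(\lambda b)$} \bigr\}
\]
is finite. The optimal dilation of the radii is then $\sqrt{C(n)}$.

Guth's theorem does not say how large these constants are. A lower bound comes
from the work of R.~Hind and E.~Kerman \cite{hk14}: if $n\geq 3$, $\lambda<2$ and
$s$ is large enough, then $P(1,s,\dots,s)$ has no symplectic embedding into
$D(\lambda)\times D(\lambda)\times \R^{2n-4}$. Taking $a=(1,s,\dots,s)$ and
$b=(1,\dots,1,s^{n-1})$, we get
\begin{equation}
\label{lower}
C(n)\geq 2, \qquad \forall n\geq 3.
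\end{equation}
The refinements of Guth's construction in \cite{hk14}, \cite{hin15} and
\cite{pvn15} aim at optimal embeddings into targets with unbounded factors, where
volume plays no role. Efficient use of the volume is achieved by F.~Schlenk's
multiple folding \cite{sch05}, for polydisks $P(1,\dots,1,s)$ with only one long
factor, and by O.~Buse and R.~Hind \cite{bh11}, for ellipsoids. We know of no
published subexponential upper bound for $C(n)$, and of no explicit one for $C(3)$.

Our first result separates the roles of the two inequalities in (\ref{guth}). The
second one needs only a dilation which does not depend on the dimension, and the
first one needs a factor which is at most linear in $n$.

\begin{thm}[Uniform embedding]
\label{main}
For every $\theta>1$ there is a number $K=K(\theta)$ with the following property.
If $n\geq 3$ and
\[
K n\, a_1 \leq b_1, \qquad \theta^n\, a_1\cdots a_n \leq b_1\cdots b_n,
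\]
then $P(a)$ embeds symplectically into $P(b)$. For $\theta=25$ one can take $K=25$.
\end{thm}

Since no $\theta<1$ can work, the range of $\theta$ is optimal except possibly
for the endpoint. In terms of the radii $R_j$ of the domain and $R_j'$ of the
target, the explicit conditions read
\[
5\sqrt{n}\, R_1 \leq R_1', \qquad 5^n R_1\cdots R_n \leq R_1' \cdots R_n'.
\]
The theorem also gives polynomial bounds for arbitrary convex domains.

\begin{cor*}[Polynomial dilation]
Let $n\geq 3$. Then $2\leq C(n)\leq 25\,n$. If $X,Y\subset \R^{2n}$ are bounded
open convex sets, and neither the Gromov width nor the volume of $X$ exceeds that
of $Y$, then $X$ embeds symplectically into $20\,n^3\, Y$.
\end{cor*}

In the lowest dimension in which Guth's phenomenon occurs, the same constructions
come close to the obstruction (\ref{lower}).

\begin{thm}[Dimension six]
\label{six}
We have $2\leq C(3)\leq 2.27$. Hence the optimal dilation of the radii lies
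between $1.41$ and $1.51$.
\end{thm}

We do not determine $C(n)$ exactly for any $n$, and we do not decide whether it is
bounded. What Theorem \ref{main} shows is that any growth of $C(n)$ is at most
linear and is due to the smallest radius alone.

The plan of the proofs is Guth's. A large factor is wrapped around a punctured
torus, and the self-intersection of an immersion of this torus into the plane is
then removed with the help of a small factor. Three things are added here. In
Section \ref{1sec} we carry out the wrapping with no loss of volume. In Section
\ref{2sec} we replace the immersed torus by a cyclic cover of a planar domain,
which bounds the loss in the second step explicitly. This step doubles the area of
the small factor, so repeating it $n-2$ times with the same factor would cost
$2^{n-2}$. In Section \ref{3sec} we use instead both of the disks produced by each
step, along a binary tree, and choose their areas so that the losses of volume
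have a bounded geometric mean. Theorem \ref{six} is proved in Section \ref{4sec}.

\section{Wrapping without loss of volume}
\label{1sec}

Given symplectic manifolds $U$ and $V$ of the same dimension, we write $U\into V$
if every compact subset of $U$ has an open neighborhood which embeds
symplectically into $V$. This relation is transitive and compatible with products.
If $P(a')\into V$ and $a_j<a_j'$ for every $j$, then the whole of $P(a)$ embeds
into $V$.

We use freely that an open rectangle of area $a$ is symplectomorphic to $D(a)$,
and that a flat open annulus of area $a$ embeds into $D(a)$ by polar coordinates.
The punctured torus of area $\sigma$ is
\[
\Sigma(\sigma) := (\R/\Z \times \R/\sigma\Z) \setminus \{(0,0)\}.
\]

The next lemma is a volume-exact version of the Main Lemma of \cite{gut08}. As
there, we combine a linear embedding into the product of a torus and a plane, an
idea which is due to L.~Polterovich, with Guth's compression along a circle, which
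avoids the puncture. The loss of volume is eliminated by making the second factor
periodic as well.

\begin{lem}
\label{wrap}
For all $a,s>0$ and every integer $N\geq 1$,
\[
D(a)\times D(s) \into \Sigma(a/N) \times D(Ns).
\]
\end{lem}

\begin{proof}
Set $\sigma:=a/N$ and represent the domain as
\[
(x,y)\in \,]0,1[\,\times\,]0,a[, \qquad (u,v)\in \,]0,1[\,\times\,]0,s[,
\]
with the form $dx\wedge dy+du\wedge dv$. It suffices to embed the subset where
$\eta<x<1-\eta$, for an arbitrary $\eta\in\,]0,1/2[$. Choose a smooth function
$f:\R\to\R$ such that
\[
f(0)=0, \qquad f(y+\sigma)=f(y)+\sigma, \qquad f'\geq 1-\eta, \qquad
f'(0)>1+s/\sigma.
\]
For $f'$ one can take a $\sigma$-periodic function of mean one with a tall and
narrow peak at $0$. Define
\[
X := \frac{x+v/\sigma}{f'(y)} \in \R/\Z, \qquad Y := f(y) \in \R/\sigma\Z, \qquad
U := u+\frac{y}{\sigma} \in \R/N\Z, \qquad V:=v.
\]
This map is symplectic, because
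\[
dX\wedge dY + dU\wedge dV = d\Bigl(x+\frac{v}{\sigma}\Bigr)\wedge dy
+ d\Bigl(u+\frac{y}{\sigma}\Bigr)\wedge dv = dx\wedge dy+du\wedge dv.
\]

Suppose that $(x,y,u,v)$ and $(x',y',u',v')$ have the same image. Then $v=v'$. The
equality of the $Y$-components gives $y-y'\in\sigma\Z$, so that of the
$U$-components gives $u-u'\in\Z$, that is $u=u'$. Using $U$ again we find
$y-y'\in N\sigma\Z=a\Z$, hence $y=y'$. Finally, $(x-x')/f'(y)$ is an integer and
$|x-x'|<1-2\eta<f'(y)$, so $x=x'$. Therefore the map is an embedding.

If $Y=0$, then $y\in\sigma\Z$ and $f'(y)=f'(0)$, so that
$0<(x+v/\sigma)/f'(y)<1$ and $X\neq 0$. Thus $(X,Y)$ belongs to $\Sigma(\sigma)$.
The point $(U,V)$ belongs to the annulus $\R/N\Z\,\times\,]0,s[$, whose area is
$Ns$.
\end{proof}

\section{Folding by cyclic covers}
\label{2sec}

We need two consequences of Moser's theorem \cite{mos65}, which says that two area
forms on a connected surface are related by a compactly supported diffeomorphism
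if their difference is compactly supported and has integral zero.

The first one is the following. Let $S_0$ be a compact connected symplectic
surface with boundary which has an orientation preserving embedding into a
connected open symplectic surface $S$ of larger area. Then $S_0$ embeds
symplectically into $S$. Indeed, the image of $S_0$ lies in the interior of a
compact connected subsurface $S_1$ whose area exceeds that of $S_0$. We can extend
the area form of $S_0$ to an area form on $S_1$ which has the same integral as the
given one and agrees with it near $\partial S_1$, and Moser's theorem applies. The
second consequence is a fibered version of the theorem, which we verify directly
below.

Statement (i) of the next lemma is a form of the familiar folding and wrapping
constructions, see \cite{lm95}, \cite{tra95} and \cite{sch05}. Statement (ii)
refines \cite[Lemma 3.1]{gut08}; the critical size $2c$ for both factors appears
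in \cite{hk14}. One argument proves both statements.

\begin{lem}
\label{fold}
Let $c,s>0$ and let $k$ be a positive integer. Then:
\begin{enumerate}
\item $D(c)\times D(s) \into D(kc)\times D(s/k+c)$;
\item $D(c)\times \Sigma(s) \into D(kc)\times D(s/k+2c)$, provided that $k\geq 2$.
\end{enumerate}
\end{lem}

\begin{proof}
By scaling, we may assume that $c=1$. Set $\ell:=1$ in case (i) and $\ell:=2$ in
case (ii), and let $D:=D(s/k+\ell)$, with area form $\omega$. A given compact
subset of $D(s)$, or of $\Sigma(s)$, lies in the interior of a compact subsurface
$S_0$ of area $s_0<s$ which is a disk, or a torus with one hole. We shall embed
$D(1)\times S_0$ into $D(k)\times D$.

\medskip

\noindent {\em A planar domain and a one-form.}
Fix $w$ with $s_0/k<w<s/k$ and a small $\eta>0$. Let $Q\subset D$ be a smooth
compact domain of area $w$, obtained from a closed disk by removing $2\ell-1$ open
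disks $H_1,\dots,H_{2\ell-1}$. We give $H_i$ area $\eta$ when $i$ is odd and, if
$\ell=2$, we give $H_2$ area $1+\eta$. If $\eta$ is small enough, the remaining
component $H_0$ of $D\setminus Q$ has area larger than $1$.

For $0\leq i\leq 2\ell-1$ choose a two-form $\rho_i=r_i\,\omega$ which is compactly
supported in $H_i$ and has integral $(-1)^{i+1}$, where $r_i\geq 0$ for odd $i$ and
$-1<r_i\leq 0$ for even $i$. The latter is possible because the even regions have
area larger than $1$. The sum $\rho$ of these forms has integral zero, so
$\rho=d\beta$ for a one-form $\beta$ which is compactly supported in $D$. By
construction,
\begin{equation}
\label{pos}
\omega+g\rho \mbox{ is an area form on } D, \qquad \forall g\in[0,1].
\end{equation}
Moreover, $\beta$ is closed near $Q$ and its period on each of the $2\ell$ boundary
circles of $Q$ is $\pm 1$. In particular, all its periods on $Q$ are integers.

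\medskip

\noindent {\em A model for the target.}
On $M:=\R/k\Z\,\times\,]0,1[\,\times D$, with coordinates $(h,g,z)$, consider the
closed forms
\[
\Omega_t := \omega + d\bigl(g\,(dh+t\beta)\bigr)
= \omega+tg\rho+dg\wedge(dh+t\beta), \qquad t\in[0,1].
\]
Since $\Omega_t^2=2(\omega+tg\rho)\wedge dg\wedge dh$, they are symplectic by
(\ref{pos}). Let $Z_t$ be the vector field which is tangent to the factor $D$ and
satisfies $\imath_{Z_t}(\omega+tg\rho)=-g\beta$. Evaluating this identity on $Z_t$
gives $\beta(Z_t)=0$, so $\imath_{Z_t}\Omega_t=-g\beta$ and
\[
L_{Z_t}\Omega_t+\frac{d}{dt}\Omega_t = -d(g\beta)+d(g\beta)=0.
\]
The field $Z_t$ preserves $h$ and $g$ and vanishes when $z$ is outside the support
of $\beta$, so its flow exists for $t\in[0,1]$. Hence $(M,\Omega_1)$ is
symplectomorphic to $(M,\Omega_0)$. The latter is the product of $D$ with an annulus
of area $k$, and embeds into $D(k)\times D$.

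\medskip

\noindent {\em The cover.}
Let $\pi:S\to \mathrm{Int}\,Q$ be the connected $k$-fold cyclic cover defined by the
periods of $\beta$ modulo $k$, equipped with the form $\pi^*\omega$. There is a
function $\varphi:S\to\R/k\Z$ such that $d\varphi=\pi^*\beta$, and its values at two
distinct points of a fiber of $\pi$ differ by a non-zero element of $\Z/k\Z$. Define
\[
\iota:\ ]0,1[^2\,\times S\to M, \qquad
\iota(\tau,g,\zeta):=\bigl(\tau-\varphi(\zeta),\,g,\,\pi(\zeta)\bigr).
\]
As $\rho$ vanishes on $Q$,
\[
\iota^*\Omega_1=\pi^*\omega+dg\wedge(d\tau-d\varphi+\pi^*\beta)
=dg\wedge d\tau+\pi^*\omega .
\]
If $\iota(\tau,g,\zeta)=\iota(\tau',g',\zeta')$, then $g=g'$ and
$\pi(\zeta)=\pi(\zeta')$, and $\tau-\tau'$ is congruent to
$\varphi(\zeta)-\varphi(\zeta')$ modulo $k$. So $\tau-\tau'$ is an integer, hence
zero, and then $\zeta=\zeta'$. Thus $\iota$ is a symplectic embedding of
$D(1)\times S$ into $(M,\Omega_1)$.

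The surface $S$ has area $kw>s_0$. In case (i), the disk $S_0$ therefore embeds
symplectically into $S$. In case (ii), $Q$ is a sphere with four holes and each of
its boundary circles has connected preimage, because its period is $\pm1$. So $S$
has four ends and Euler characteristic $-2k$, and its genus is $k-1\geq 1$. Hence
$S_0$ embeds into $S$ smoothly, and then also symplectically.
\end{proof}

By applying Lemma \ref{wrap} to the last two factors and then Lemma \ref{fold} (ii)
with $k=2$ to the first two, we obtain our basic step: for every integer $N\geq 1$,
\begin{equation}
\label{step}
P(c,a,s)\into P\Bigl(2c,\ 2c+\frac{\sigma}{2},\ Ns\Bigr), \qquad
\mbox{where } \sigma:=\frac{a}{N}.
\end{equation}
The volume of the right-hand side is exactly $1+4c/\sigma$ times that of the
left-hand side.

\section{Embeddings in arbitrary dimension}
\label{3sec}

We first make all the factors but one small. Given an integer $p\geq 2$ and a number
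$\alpha\geq 1$, set
\[
L(u):=1+\frac{4}{2^p-2}\bigl(1+\alpha^{-p}u^{1-p}\bigr), \qquad
\Lambda=\Lambda(p,\alpha):=\exp\int_0^1\log L(u)\,du .
\]
The function $L$ is decreasing and larger than $1$ on $]0,1]$, and its logarithm is
integrable. By dominated convergence, $\Lambda$ tends to $1+4/(2^p-2)$ as
$\alpha\to\infty$, so it can be made arbitrarily close to $1$. For $(p,\alpha)=(2,1)$
we have $L(u)=3+2/u\leq 5/u$, and hence
\begin{equation}
\label{5e}
\Lambda(2,1)\leq 5e.
\end{equation}

\begin{prop*}[Reduction to one long factor]
There is a number $\kappa=\kappa(p,\alpha)$ such that for every $n\geq 3$ and all
$a_2,\dots,a_n>0$
\[
P(1,a_2,\dots,a_n)\into P(c_1,\dots,c_{n-1},s),
\]
for suitable positive numbers which satisfy
\[
c_j\leq\kappa n, \qquad c_1\cdots c_{n-1}\,s\leq\Lambda^{n-2}\,a_2\cdots a_n .
\]
One can take $\kappa(2,1)=6$.
\end{prop*}

\begin{proof}
Set $m:=n-2$ and, for $t\geq 1$,
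\[
\gamma(t):=t+m\Bigl(\frac{\alpha t}{m}\Bigr)^p, \qquad
\delta(t):=2\bigl(\gamma(2t)-2\gamma(t)\bigr)
=2(2^p-2)\,m\Bigl(\frac{\alpha t}{m}\Bigr)^p .
\]
Both functions are increasing. With $\kappa:=3+2(3\alpha)^p$ we have
\begin{equation}
\label{kappa}
\gamma(2m+1)\leq\kappa n, \qquad \delta(m)\leq\kappa n.
\end{equation}
For $(p,\alpha)=(2,1)$ these inequalities hold with $\kappa=6$, since
$\gamma(2m+1)=6m+5+1/m$ and $\delta(m)=4m$.

Call a factor $D(a_j)$ with $2\leq j\leq n-1$ {\em large} if $a_j\geq\delta(m)$, and
let $r\leq m$ be the number of large factors. We remove them by $r$ applications of
(\ref{step}). Before the $t$-th application, our polydisk consists of
\begin{itemize}
\item $t$ disks labeled $t,t+1,\dots,2t-1$, where the disk labeled $i$ has area at
most $\gamma(i)$;
\item the factors $D(a_j)$, $2\leq j\leq n-1$, which have not been removed yet;
\item the last factor, whose current area we denote by $s$.
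\end{itemize}
This holds for $t=1$, if we give the label $1$ to $D(1)$.

Let $t\leq r$. Let $D(c)$ be the disk labeled $t$, and let $D(a)$ be one of the
remaining large factors. Since $a\geq\delta(t)$, the integer
$N:=\lceil a/\delta(t)\rceil$ is at most $2a/\delta(t)$, so that
\[
\frac{\delta(t)}{2}\leq\sigma=\frac{a}{N}\leq\delta(t).
\]
We apply (\ref{step}) to $D(c)\times D(a)\times D(s)$ and give the labels $2t$ and
$2t+1$ to the first two disks which it produces. Their areas are at most
\[
2c+\frac{\sigma}{2}\leq 2\gamma(t)+\frac{\delta(t)}{2}=\gamma(2t)\leq\gamma(2t+1),
\]
so the above description holds for $t+1$. The volume has been multiplied by
\[
1+\frac{4c}{\sigma}\leq 1+\frac{8\gamma(t)}{\delta(t)}=L\Bigl(\frac{t}{m}\Bigr).
\]

After $r$ applications all labels are at most $2m+1$, and the factors which have not
been touched have area less than $\delta(m)$. By (\ref{kappa}), every factor except
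the last one has area at most $\kappa n$. Since $L$ is decreasing and larger than
$1$, the volume has been multiplied in total by at most
\[
\prod_{t=1}^{m}L\Bigl(\frac{t}{m}\Bigr)
\leq\exp\Bigl(m\int_0^1\log L(u)\,du\Bigr)=\Lambda^{m}. \qedhere
\]
\end{proof}

It remains to fold the long factor into the others.

\setcounter{thm}{0}

\begin{thm}[Uniform embedding]
For every $\theta>1$ there is a number $K=K(\theta)$ with the following property.
If $n\geq 3$ and
\[
K n\, a_1 \leq b_1, \qquad \theta^n\, a_1\cdots a_n \leq b_1\cdots b_n,
\]
then $P(a)$ embeds symplectically into $P(b)$. For $\theta=25$ one can take $K=25$.
\end{thm}

\begin{proof}
Fix $p$ and $\alpha$ as above and an integer $q\geq 3$. We claim that
$P(a)\into P(b)$ whenever
\begin{equation}
\label{suff}
q\kappa n\,a_1\leq b_1, \qquad
\frac{q-1}{q-2}\Bigl(1+\frac1q\Bigr)^{n-1}\Lambda^{n-2}\,a_1\cdots a_n
\leq b_1\cdots b_n .
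\end{equation}
By scaling, we may assume that $a_1=1$. Let $c_1,\dots,c_{n-1},s$ be given by the
Proposition, and set $k_j:=\lfloor b_j/c_j\rfloor$ for $1\leq j\leq n-1$. By the
first condition in (\ref{suff}),
\[
k_j\geq q, \qquad k_jc_j\leq b_j\leq\Bigl(1+\frac1q\Bigr)k_jc_j .
\]
We apply Lemma \ref{fold} (i) to the $j$-th factor and the last one, for
$j=1,\dots,n-1$ in turn, and get
\[
P(c_1,\dots,c_{n-1},s)\into P(k_1c_1,\dots,k_{n-1}c_{n-1},s_{n-1}),
\]
where $s_0=s$ and $s_j=s_{j-1}/k_j+c_j$. Using both conditions in (\ref{suff}) and
$b_1\leq b_n$, we find
\begin{align*}
s_{n-1}&\leq\frac{s}{k_1\cdots k_{n-1}}+\kappa n\sum_{i\geq 0}q^{-i}
\leq\Bigl(1+\frac1q\Bigr)^{n-1}\frac{\Lambda^{n-2}\,a_1\cdots a_n}{b_1\cdots b_{n-1}}
+\frac{q\kappa n}{q-1}\\
&\leq\frac{q-2}{q-1}\,b_n+\frac{1}{q-1}\,b_n=b_n .
\end{align*}
This proves the claim.

Given $\theta>1$, fix $\theta_0\in\,]1,\theta[$ and choose $p$, $\alpha$ and $q$ so
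that $\Lambda\,(q-1)/(q-2)\leq\theta_0$. Since $1+1/q\leq(q-1)/(q-2)$, the
coefficient in the second condition of (\ref{suff}) is at most $\theta_0^n$. Set
$K:=q\kappa\theta/\theta_0$. Under the hypotheses of the theorem, the claim applies
to $(\theta/\theta_0)a$ in place of $a$, and so $P(a)$ embeds into $P(b)$.

For the explicit constants take $(p,\alpha)=(2,1)$ and $q=4$. Then $q\kappa=24$ and,
by (\ref{5e}), the coefficient in the second condition is at most
\[
\frac{15}{8}\Bigl(\frac{25e}{4}\Bigr)^{n-2}<17^n .
\]
If $K=\theta=25$, the claim therefore applies to $(25/24)a$, and we conclude as
before.
\end{proof}

\begin{proof}[Proof of the Corollary]
The lower bound for $C(n)$ is (\ref{lower}). If (\ref{nec}) holds, then $a$ and
$25n\,b$ satisfy the explicit hypotheses of Theorem \ref{main}, so $P(a)$ embeds into
$P(25n\,b)$.

Let $E(a)\subset\R^{2n}$ be the ellipsoid $\sum_j\pi|z_j|^2/a_j<1$. It has Gromov
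width $a_1$, and $P(a/n)\subset E(a)\subset P(a)$. By John's theorem \cite{joh48} and
the symplectic normal form of ellipsoids, we may assume after affine symplectic
transformations that
\[
E(a)\subset X\subset E(4n^2a), \qquad E(b)\subset Y\subset E(4n^2b).
\]
The hypotheses then show that $a$ and $4n^2b$ satisfy (\ref{nec}), and hence so do
$4n^2a$ and $16n^4b$. Therefore $X\subset P(4n^2a)$ embeds into
\[
P(400\,n^5b)\subset E(400\,n^6b)=20\,n^3E(b)\subset 20\,n^3\,Y. \qedhere
\]
\end{proof}

\section{Embeddings in dimension six}
\label{4sec}

When $n=3$ there is at most one factor to be wrapped, and we can use the full strength
of Lemma \ref{fold} (ii), with all the sheets for which there is room.

\begin{thm}[Dimension six]
We have $2\leq C(3)\leq 2.27$. Hence the optimal dilation of the radii lies
between $1.41$ and $1.51$.
\end{thm}

\begin{proof}
The lower bound is (\ref{lower}). Set $\lambda:=2.27$. By scaling, it is enough to
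prove that $P(1,a_2,a_3)\into P(\lambda b)$ whenever
\[
1\leq b_1\leq b_2\leq b_3, \qquad a_2a_3\leq b_1b_2b_3 .
\]
We write
\[
x:=\lambda b_1, \qquad y:=\lambda b_2, \qquad k:=\lfloor x\rfloor\geq 2,
\]
and we use that $\lfloor t\rfloor\geq 2t/3$ for $t\geq 2$. The following four cases
cover all possibilities.

\medskip

\noindent {\em Case 1: $a_2>k(y-1)$.}
Let $N:=\lceil a_2/(k(y-2))\rceil$. By Lemma \ref{wrap} and Lemma \ref{fold} (ii),
\[
P(1,a_2,a_3)\into D(1)\times\Sigma(a_2/N)\times D(Na_3)
\into P\Bigl(k,\ \frac{a_2}{Nk}+2,\ Na_3\Bigr).
\]
The first two areas on the right are at most $x$ and $y$. Moreover,
\[
N\leq\frac{a_2}{k(y-2)}+1\leq\frac{a_2}{k}\Bigl(\frac{1}{y-2}+\frac{1}{y-1}\Bigr).
\]
The functions $y/(y-2)$ and $y/(y-1)$ are decreasing for $y>2$, and $y\geq x$. Hence
\[
Na_3\leq\frac{xy\,b_3}{\lambda^2k}\Bigl(\frac{1}{y-2}+\frac{1}{y-1}\Bigr)
\leq\frac{F(x)}{\lambda^2k}\,b_3,
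\]
where
\[
F(x):=\frac{x^2}{x-2}+\frac{x^2}{x-1}=2x+3+\frac{4}{x-2}+\frac{1}{x-1}.
\]
So we must check that $F(x)\leq\lambda^3k$. If $\lambda\leq x<3$, then $k=2$, and the
convexity of $F$ gives
\[
F(x)\leq\max\{F(\lambda),F(3)\}<23.2<2\lambda^3 .
\]
If $x\geq 3$, then $F(x)\leq 2x+7.5<2k+9.5<6k<\lambda^3k$.

\medskip

\noindent {\em Case 2: $b_1b_2/\lambda\leq a_2\leq k(y-1)$.}
Here $a_3\leq\lambda b_3$, and Lemma \ref{fold} (i) gives
\[
P(1,a_2,a_3)\into P(k,\ a_2/k+1,\ a_3)\subset P(\lambda b).
\]

\medskip

\noindent {\em Case 3: $a_2\leq b_2$.}
Let $k':=\lfloor y/a_2\rfloor\geq 2y/(3a_2)$. By folding the third factor into the
second one and then into the first one, with Lemma \ref{fold} (i), we get
\[
P(1,a_2,a_3)\into P\Bigl(k,\ k'a_2,\ \frac{a_3}{kk'}+\frac{a_2}{k}+1\Bigr).
\]
The first two areas are at most $x$ and $y$, and the third one is at most
\[
\Bigl(\frac{9}{4\lambda^2}+\frac12+1\Bigr)b_3<\lambda b_3 .
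\]

\medskip

\noindent {\em Case 4: $b_2<a_2<b_1b_2/\lambda$.}
Set $t:=a_2/b_2$ and $j:=\lceil t\rceil$, so that $j<2t<2b_1/\lambda<b_1$. Let
$k':=\lfloor x/j\rfloor\geq 2x/(3j)$. By folding the second factor and then the third
one into the first one, we get
\[
P(1,a_2,a_3)\into P\Bigl(j,\ \frac{a_2}{j}+1,\ a_3\Bigr)
\into P\Bigl(k'j,\ \frac{a_2}{j}+1,\ \frac{a_3}{k'}+j\Bigr).
\]
We have $k'j\leq x$ and $a_2/j+1\leq b_2+1\leq y$. Since $a_3\leq b_1b_3/t$ and
$\lambda^2>5$,
\[
\frac{a_3}{k'}+j\leq\frac{3j}{2\lambda t}\,b_3+\frac{2}{\lambda}\,b_1
\leq\frac{5}{\lambda}\,b_3<\lambda b_3 . \qedhere
\]
\end{proof}

\begin{rem*}
The two gaps which remain both come from the basic step (\ref{step}). Its first two
factors are at least twice as large as the disk which is used, and the binary tree
has depth about $\log_2 n$; this produces the factor $n$ in Theorem \ref{main}. In
dimension six, Lemma \ref{fold} (ii) places in $D(1)\times D(1)$, enlarged to
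$D(\lambda)\times D(\lambda)$, a punctured torus whose area $2(\lambda-2)$ tends to
zero as $\lambda$ decreases to $2$. So the present constructions cannot reach the
value $2$ in (\ref{lower}).
\end{rem*}

\end{document}
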